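\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rd}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

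\begin{document}
\title[Orbit averaging in a confining potential]{Orbit averaging for solutions to the\\ Vlasov--Poisson--Landau system in a confining potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Vlasov--Poisson--Landau system in slab symmetry, with Coulomb collisions of frequency $\nu$ and the external potential $\Phi=\frac{x^2}2+\frac{\ep x^4}2$. We prove that, on the collisional time scale $t\sim\nu^{-1}$, solutions starting near a monotone collisionless steady state follow the orbit-averaged Landau equation, with the optimal error $O(\nu)$. The steady state may be far from Maxwellian, and in the gravitational case its mass is arbitrary. For data prepared to order $\nu$, the approximation lasts as long as the averaged solution stays regular. The proof uses an energy--Casimir functional whose Casimir moves with the averaged solution.
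\end{abstract}
\maketitle

\section{Introduction}
Consider the Vlasov--Poisson--Landau system in slab symmetry
\begin{equation}\label{eq:VPL}
\rd_tf+v_1\rd_xf-\rd_x(\Phi+\varphi)\rd_{v_1}f=\nu Q(f,f),\qquad \varphi=\varphi[f]:=\frac\sigma2|x|*\int_{\R^3}f\ud v .
\end{equation}
Here $f(t,x,v)\geq0$, $x\in\R$, $v=(v_1,w)\in\R\times\R^2$, and $\Phi(x)=\frac{x^2}2+\frac{\ep x^4}2$ with any $\ep\geq0$. The force is gravitational if $\sigma=1$ and electrostatic if $\sigma=-1$. The collision frequency is $\nu\in(0,1]$, and $Q$ is the Landau operator with Coulomb kernel:
\begin{gather*}
Q(g,f)=\nabla_v\cdot\big(A[g]\nabla_vf-b[g]f\big)=A[g]:\nabla_v^2f+8\pi gf,\\
A[g]=a*_vg,\qquad a(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big),\qquad b[g]=\nabla_v\cdot A[g].
\end{gather*}

Chaturvedi and Luk \cite{CL22} proved phase mixing for the linear transport part of \eqref{eq:VPL}, and asked how it interacts with collisions. The picture used in stellar dynamics and in plasma confinement has two stages. Phase mixing first brings the gas near a steady state of the collisionless system. The gas then drifts through a family of such states on the time scale $\nu^{-1}$, driven by the collision operator averaged over particle orbits. In this paper we justify the second stage.

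A profile $\sF(E,w)$, $E\geq0$, generates the collisionless steady state
\begin{equation}\label{eq:steady}
F=\sF(H,w),\quad H=\frac{v_1^2}2+V(x),\quad V''=\Phi''+\sigma\int_{\R^3}F\ud v,\quad V(0)=V'(0)=0.
\end{equation}
Write $\sF=e^{-E-|w|^2/2}u$, and regard $u$ also as a function of $(\zeta,w)\in\R^2\times\R^2$ through $E=|\zeta|^2/2$. We call $\sF$ \emph{admissible} if
\begin{itemize}
\item $u\in W^{10,\infty}(\R^4)$ and $\inf u>0$,
\item $p:=-\rd_E\log\sF$ satisfies $\inf p>0$, and
\item in the case $\sigma=-1$, $\int\sF(v_1^2/2,w)\ud v<1$.
\end{itemize}
The potential $V$ is then even and convex. Let $\Pi$ denote the time average along the closed orbits of $H$, with $w$ fixed. The \emph{orbit-averaged Landau equation}, in the slow time $\tau=\nu t$, is
\begin{equation}\label{eq:OA}
\rd_\tau\sF+\Pi(\rd_\tau V)\,\rd_E\sF=\Pi Q(F,F),
\end{equation}
where $V$, $F$ and $\Pi$ are determined at each $\tau$ by \eqref{eq:steady}. A solution on $[0,\tau_*]$ is \emph{regular} if it is admissible uniformly in $\tau$, and $u$ is Lipschitz in $\tau$ with values in $W^{8,\infty}$.

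A \emph{weak solution} of \eqref{eq:VPL} is a bounded $f\geq0$ of bounded energy, weakly continuous in $L^1$, which solves the equation in distributions with $Q(f,f)=\nabla_v^2:(A[f]f)-2\nabla_v\cdot(b[f]f)$. We write $\Ent(f|F)=\iint(f\log\frac fF-f+F)\ud v\ud x$.

Our main result is the following.
\begin{theorem}\label{thm:main}
Let $\ep\geq0$ and $\sigma=\pm1$. Every admissible profile is the initial value of a regular solution of \eqref{eq:OA} on an interval of positive length.

Let $\sF$ be any regular solution on any interval $[0,\tau_*]$, let $F_0=F(0)$, and let $K>0$. There exist $C,\nu_0>0$, depending only on $\ep$, $\sF$, $\tau_*$ and $K$, with the following property. Suppose that $0\leq f_0\leq K$, that $f_0$ and $F_0$ have the same mass, that $\Ent(f_0|F_0)<\infty$, and that one of the following holds:
\begin{itemize}
\item[(a)] $8\pi K\tau_*<1$;
\item[(b)] $\nu\leq\nu_0$, $K^{-1}F_0\leq f_0\leq KF_0$ and $\Ent(f_0|F_0)\leq K\nu^2$.
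\end{itemize}
Then \eqref{eq:VPL} has a weak solution on $[0,\tau_*/\nu]$ with initial data $f_0$ such that
\begin{equation}\label{eq:main}
\sup_{0\leq t\leq\tau_*/\nu}\Ent\big(f(t)\,|\,F(\nu t)\big)\leq C\big(\Ent(f_0|F_0)+\nu^2\big).
\end{equation}
In case {\rm(b)}, moreover, $C^{-1}F(\nu t)\leq f(t)\leq CF(\nu t)$ and $\sup_x|\rd_t\varphi|\leq C\nu$.
\end{theorem}

We comment on the statement before describing the proof.

\begin{remark}[Size of the data and of the time interval]
For $\sigma=1$ there is no smallness assumption. For instance, every smooth positive profile with $\rd_E\sF<0$ that agrees with a multiple of $e^{-E-|w|^2/2}$ outside a compact set is admissible. The limit dynamics is nontrivial, since $\frac{\mathrm d}{\mathrm d\tau}\iint F\log F=\iint Q(F,F)\log F$ is negative unless $F$ is Maxwellian in $v$ at every $x$.

In case (a), the perturbation may be rough, may contain vacuum, and may have size independent of $\nu$. Case (b) includes $f_0=F_0$. There the time of validity is limited only by the lifespan of the averaged solution, which can be arbitrarily long (Remark~\ref{rmk:long}).
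\end{remark}

\begin{remark}[Sharpness and the choice of $\Phi$]
For $f_0=F_0$, \eqref{eq:main} gives $\|f(t)-F(\nu t)\|_{L^1}\ls\nu$, and this rate is optimal (Remark~\ref{rmk:sharp}). We do not need the period of the orbits to vary, so $\ep=0$ is allowed. In that case the center of mass oscillates without damping, and the first term on the right of \eqref{eq:main} cannot be replaced by a decaying one.
\end{remark}

\begin{remark}[What is left open]
We do not prove the first stage of the picture above: the data are assumed to be near a monotone steady state. We do not treat spherical symmetry, and we make no claim about uniqueness or higher regularity of $f$. The estimates do apply to every classical solution that stays comparable to $F_0$, since Section~\ref{sec:conv} is unchanged if the mollifier there is removed.
\end{remark}

\begin{remark}[Method of proof]
Each $F(\tau)$ minimizes an energy--Casimir functional. The collisionless flow conserves this functional exactly, so it varies only at rate $\nu$, even when we let the Casimir depend on $\tau$. Three points then need care.

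First, the Casimir is not the Boltzmann entropy, so the $H$-theorem does not apply. We replace it by an inequality whose right-hand side contains no derivative of $f$ (Lemma~\ref{lem:H}). Second, this right-hand side has a term linear in $f-F$. Equation \eqref{eq:OA} makes this term a total time derivative up to quadratic errors (Lemma~\ref{lem:corrector-evolution}). Third, the estimate uses an $L^\infty$ bound, which the maximum principle gives only for $8\pi K\nu t<1$. To go further, we combine the dissipation with a hypoelliptic estimate at the scale $\sqrt\nu$ (Proposition~\ref{prop:pointwise}).
\end{remark}

\subsection{Related results}

\subsection*{The orbit-averaged equation}
Equations of the type \eqref{eq:OA} are standard models for star clusters \cite{Henon,Cohn,BT} and, under the name of bounce averaging, for confined plasmas \cite{KKMM}. See \cite{Chavanis} for formal derivations. For a single particle in a given Hamiltonian with weak noise, the corresponding limit is the averaging principle of Freidlin and Wentzell \cite{FW}. We know of no earlier rigorous derivation of \eqref{eq:OA} from the Vlasov--Poisson--Landau system.

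\subsection*{Phase mixing in a confining potential}
After \cite{CL22}, nonlinear phase mixing was proved on long finite time intervals for small data in a Kepler potential \cite{CL24} and near Schwarzschild \cite{Eo}. These works are collisionless.

\subsection*{Collisional problems}
Guo \cite{Guo} proved global stability of the Maxwellian for the Vlasov--Poisson--Landau system on the torus. The weakly collisional regime was treated by Chaturvedi--Luk--Nguyen \cite{CLN}; see also \cite{ZZ}. Linear collisional equations in confining potentials are studied in \cite{CDHMMS}. All these results concern perturbations of a Maxwellian. For large inhomogeneous data there is a short-time theory of the Landau equation \cite{HST}. The $L^\infty$ bound behind condition (a) goes back to \cite{AP}.

\subsection*{Energy--Casimir and relative entropy methods}
The energy--Casimir method is classical \cite{Arnold,GR,LMR}, and modulating a conserved quantity is the idea of the relative entropy method \cite{Yau,Brenier}. The closest precedents that we know are the uses of Arnold's functional for viscous vortices by Gallay--\v Sver\'ak \cite{GS} and Dolce--Gallay \cite{DG}. Lemma~\ref{lem:coercive} is an application of McCann's displacement convexity \cite{McCann}. Inequality \eqref{eq:Hardy} is a one-dimensional relative of the inequalities in \cite{BL,LMR}.

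\section{The energy-angle variables}\label{sec:variables}
In this section $\sF$ is an admissible profile. Constants depend on $\ep$ and on the bounds in the definition of admissibility. We set $q_0=-\rd_E\sF=p\sF$. A function of $x$ is \emph{localized of order $n$} if its derivatives up to order $n$ are $O(e^{-cx^2})$ for some $c>0$.

\subsection{The change of variables}
On functions invariant under rotations of $\zeta$,
$$\rd_Eu=|\zeta|^{-1}\rd_{|\zeta|}u=\frac12\int_0^1(\Delta_\zeta u)(\sqrt s\,\zeta,w)\ud s .$$
Hence $\rd_E$ maps invariant functions in $W^{j+2,\infty}$ to $W^{j,\infty}$, and
\begin{equation}\label{eq:E-derivatives}
|\rd_E^j\rd_w^\alpha u|\ls\jap E^{-j/2}\|u\|_{W^{8,\infty}},\qquad j+|\alpha|\leq4.
\end{equation}
The function $\varrho(U)=\int\sF(U+v_1^2/2,w)\ud v$ is $C^1$, positive and decreasing. So the equation $V''=\Phi''+\sigma\varrho(V)$ in \eqref{eq:steady} has a unique solution, which is even and satisfies $V''\approx1+\ep x^2$. The density $\rho_F=\varrho(V)$ is largest at $x=0$, and $V=\Phi+\varphi[F]-\varphi[F](0)$.

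We use the coordinates $Z=(\zeta_1,\zeta_2,w)=(\zeta_1,v)$, where $\zeta_1=\sign(x)\sqrt{2V(x)}$ and $\zeta_2=v_1$. Then $H=|\zeta|^2/2$ and $F=\mu u$ with $\mu=e^{-|Z|^2/2}$. If $J=\mathrm dx/\mathrm d\zeta_1$, the transport operator is
$$\cT:=v_1\rd_x-V'\rd_{v_1}=J^{-1}(\zeta_2\rd_{\zeta_1}-\zeta_1\rd_{\zeta_2}).$$
Let $O_\vartheta$ be the rotations generated by $\zeta_2\rd_{\zeta_1}-\zeta_1\rd_{\zeta_2}$. We have
\begin{equation}\label{eq:Pi}
\Pi g=\int_0^{2\pi}\omega\;g\circ O_\vartheta\ud\vartheta,\qquad\omega(\zeta,\vartheta)=\frac{J\circ O_\vartheta}{\int_0^{2\pi}J\circ O_{\vartheta'}\ud\vartheta'} .
\end{equation}
The operator $\Pi$ is an orthogonal projection in $L^2(\mathrm dx\ud v)$, and it commutes with multiplication by functions of $(H,w)$.

\begin{lemma}\label{lem:J}
We have $0<J\ls1$ and $|\rd_{\zeta_1}^jJ|\ls J$ for $j\leq10$. Consequently $|\rd_\zeta^\alpha\omega|\ls\omega$ for $|\alpha|\leq10$, and $\Pi$ is bounded on $W^{j,\infty}(\R^4_Z)$ for $j\leq10$.
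\end{lemma}
\begin{proof}
Write
$$J=\frac{\sqrt{2V/x^2}}{V'/x},\qquad\frac{V'}x=\int_0^1V''(sx)\ud s,\qquad\frac{2V}{x^2}=2\int_0^1(1-s)V''(sx)\ud s.$$
Both integrals are comparable to $1+\ep x^2$. If $\rho_F$ is localized of order $j$, their derivatives up to order $j$ are $O(1+\ep x^2)$, and so $|\rd_x^iJ|\ls J$ for $i\leq j$. Since $\rho_F(x)=\int(\mu u)(\zeta_1(x),v)\ud v$ and $\zeta_1'=1/J$, the density is then localized of order $j+1$, provided $j<10$. We conclude by induction from $j=0$, using $\rd_{\zeta_1}=J\rd_x$.
\end{proof}

\subsection{The linearized Poisson equation}
The next lemma will determine $\rd_\tau V$.
\begin{lemma}\label{lem:Poisson}
Let $S$ be even and localized of order $n\leq8$, with $\int S=0$. Then
\begin{equation}\label{eq:Poisson}
\phi''+\sigma\int q_0(\phi-\Pi\phi)\ud v=S
\end{equation}
has a unique even solution with $\phi(0)=0$ and $\phi'\in L^2$. It is bounded, $\phi'$ is localized of order $n+1$, and these bounds are linear in those of $S$.
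\end{lemma}
\begin{proof}
Since $\int q_0\ud v=-\rho_F'/V'$, an integration by parts gives, for $\phi(0)=0$,
\begin{equation}\label{eq:Hardy}
\iint q_0(\phi-\Pi\phi)^2\leq\iint q_0\phi^2=\int\rho_F\Big(\frac{2\phi\phi'}{V'}-\frac{V''\phi^2}{V'^2}\Big)\leq\int\frac{\rho_F}{V''}\,\phi'^2 .
\end{equation}
If $\sigma=1$, then $\rho_F/V''\leq\rho_F(0)/(1+\rho_F(0))<1$. So for either sign the form $\int\phi'^2-\sigma\iint q_0(\phi-\Pi\phi)^2$ is bounded and coercive, and the Lax--Milgram theorem applies. Both $S$ and the integral term in \eqref{eq:Poisson} have integral zero. We may therefore add constants to the test functions, and \eqref{eq:Poisson} holds across $x=0$.

From $|\phi|\ls|x|^{1/2}$ and \eqref{eq:Poisson} we see that $\phi''$ is localized of order $0$. As $\phi'\in L^2$, so is $\phi'$. Higher derivatives follow by iterating \eqref{eq:Poisson}, using Lemma~\ref{lem:J} and $q_0/\mu\in W^{8,\infty}$.
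\end{proof}

\section{The orbit-averaged equation}
\subsection{Reformulation}
For an admissible profile, let $\phi$ be the solution of \eqref{eq:Poisson} with $S=\sigma\int\Pi Q(F,F)\ud v$. Lemma~\ref{lem:Poisson} applies with $n=8$, because $Q$ conserves mass. We write $\dot V=\rd_\tau V$.

\begin{lemma}\label{lem:Vdot}
Let $\sF(\tau)$ be uniformly admissible, with $u$ Lipschitz in $\tau$ with values in $W^{8,\infty}$. Then $\sF$ solves \eqref{eq:OA} if and only if
\begin{equation}\label{eq:OA2}
\rd_\tau\sF=\Pi Q(F,F)+q_0\Pi\phi .
\end{equation}
In this case $\dot V=\phi$, the mass of $F$ is constant, and $\phi$, $\zeta_1(x)$ and $\log J(\zeta_1)$ are Lipschitz in $\tau$ with values in $L^\infty$.
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:steady} gives
$$\dot V''+\sigma\dot V\int q_0\ud v=\sigma\int\rd_\tau\sF\ud v,\qquad\dot V(0)=\dot V'(0)=0 .$$
In particular $\dot V$ grows at most linearly. If \eqref{eq:OA2} holds, $\phi$ solves the same Cauchy problem, so $\dot V=\phi$. If \eqref{eq:OA} holds, $\dot V$ solves \eqref{eq:Poisson}. Integrating that equation gives $\int\dot V''=0$, so $\dot V'\in L^2$, and again $\dot V=\phi$. The identity $\int\dot V''=0$ is the conservation of mass.

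The functions $\dot V/\zeta_1$, $\dot V/V'$ and $\dot V''$ are bounded. With the formula for $J$ in Lemma~\ref{lem:J}, this gives the claims on $\zeta_1$ and $\log J$. It follows that $\phi(\tau)-\phi(\tau')$ solves \eqref{eq:Poisson} at time $\tau$, with a source of integral zero and size $O(|\tau-\tau'|e^{-cx^2})$. Lemma~\ref{lem:Poisson} with $n=0$ finishes the proof.
\end{proof}

With $A=A[F]$, we have
\begin{equation}\label{eq:Qmu}
\mu^{-1}Q(F,F)=A:\nabla_v^2u-2Av\cdot\nabla_vu+c[F]u,\qquad c[F]:=v\cdot Av-\tr A+8\pi F .
\end{equation}
Since $a(z)z=0$,
\begin{equation}\label{eq:null}
A[g]v=a*_v(vg),\qquad v\cdot A[g]v=\int v'\cdot a(v-v')v'\,g(v')\ud v' .
\end{equation}
Thus $A$, $Av$ and $v\cdot Av$ are bounded in $W^{10,\infty}(\R^4_Z)$. Also $|b[F]|\ls\jap v^{-2}$.

Extend $A$ by zero to a $4\times4$ matrix. As $u$ is rotation invariant, \eqref{eq:Pi} and \eqref{eq:Qmu} turn \eqref{eq:OA2} into the following equation on $\R^4$:
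\begin{equation}\label{eq:u}
\rd_\tau u=\bar A:\nabla_Z^2u+\bar B\cdot\nabla_Zu+\bar c\,u-\beta\Big(\frac{\zeta\cdot\nabla_\zeta u}{|\zeta|^2}-u\Big).
\end{equation}
Its coefficients are
\begin{gather*}
\bar A=\int\omega\,O_\vartheta^T(A\circ O_\vartheta)O_\vartheta\ud\vartheta,\qquad\bar B=-2\int\omega\,O_\vartheta^T\big((Av)\circ O_\vartheta\big)\ud\vartheta,\\
\bar c=\Pi c[F],\qquad\beta=\Pi\phi .
\end{gather*}
They are equivariant under the rotations and bounded in $W^{10,\infty}$. Moreover $\bar A\geq0$, and $\beta$ depends only on $(\tau,\zeta)$ and vanishes at $\zeta=0$.

\subsection{Local existence}
Let $\|u\|=\sup_Z\big(\sum_{|\alpha|\leq10}|\rd^\alpha u|^2\big)^{1/2}$.

\begin{lemma}\label{lem:linear}
Given coefficients with the properties just listed, and invariant data in $W^{10,\infty}$, the linear equation \eqref{eq:u} has a unique solution in $L^\infty_\tau W^{10,\infty}$. It is invariant, and
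$$\|u(\tau)\|\leq e^{C\tau}\|u(0)\|,\qquad\|\rd_\tau u\|_{W^{8,\infty}}\leq C\|u\| .$$
\end{lemma}
\begin{proof}
Uniqueness follows from the maximum principle. For existence, we mollify the data and coefficients with a radial kernel, subtract from $\beta$ its value at $\zeta=0$, and add a small multiple of the identity to $\bar A$. It then suffices to prove the bounds for smooth solutions.

Let $B_0=\beta\zeta/|\zeta|^2$. The Taylor polynomial of $\beta$ of degree $9$ at the origin is a polynomial in $|\zeta|^2$ without constant term. Subtracting it, we find
$$|\nabla^jB_0|\ls1\quad(j\leq9),\qquad|\nabla^{10}B_0|\ls1+|\zeta|^{-1}.$$
By symmetry $|\nabla_\zeta u|\ls\min(1,|\zeta|)\|u\|$, so $|\nabla^{10}B_0||\nabla_\zeta u|\ls\|u\|$. Therefore, with $P=\rd_\tau-\bar A:\nabla^2-(\bar B-B_0)\cdot\nabla$ and $|\alpha|\leq10$,
$$P\rd^\alpha u=\sum_l\alpha_l\,\rd_l\bar A:\nabla^2\rd^{\alpha-e_l}u+O(\|u\|).$$
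We now use Oleinik's inequality \cite[Lemma 3.2.3]{SV}: if $\bar A\geq0$ on $\R^n$ and $U$ is symmetric, then $|\rd_l\bar A:U|^2\ls\|\nabla^2\bar A\|_\infty\tr(U\bar AU)$. It shows that the terms containing $\rd_l\bar A$ in $P\sum_\alpha|\rd^\alpha u|^2$ are absorbed by $-2\sum_\alpha\bar A\nabla\rd^\alpha u\cdot\nabla\rd^\alpha u$. Hence $P\sum_\alpha|\rd^\alpha u|^2\ls\|u\|^2$, and the maximum principle gives the first bound. The second follows from the equation.
\end{proof}

\begin{proposition}\label{prop:local}
Every admissible profile is the initial value of a regular solution of \eqref{eq:OA}. The time of existence is bounded below in terms of the bounds in the definition of admissibility.
\end{proposition}
\begin{proof}
Consider the invariant functions on $[0,\tau_0]\times\R^4$ with $u(0)=u_0$ and $\|u(\tau)\|\leq2\|u_0\|$ that are $L$-Lipschitz in $\tau$ with values in $W^{8,\infty}$. They form a convex set, compact for locally uniform convergence. If $L\tau_0$ is small, all its elements are admissible, with bounds depending only on $u_0$.

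Given an element, compute its coefficients and solve the linear equation \eqref{eq:u} with data $u_0$. By Lemma~\ref{lem:linear}, this map preserves the set if we choose $L$ large and then $\tau_0$ small. It is continuous, by compactness and the uniqueness statements in Lemmas~\ref{lem:Poisson} and~\ref{lem:linear}. The Schauder--Tychonoff theorem gives a fixed point, which solves \eqref{eq:OA} by Lemma~\ref{lem:Vdot}.
\end{proof}

\begin{remark}\label{rmk:long}
Suppose that the constant $u=u_*$ is admissible. Then $u-u_*$ solves \eqref{eq:u} with the extra source $u_*(\bar c+\beta)$. This source has norm $O(\|u-u_*\|)$, since $Q(\mu,\mu)=0$. The proof of Lemma~\ref{lem:linear} gives $\|u(\tau)-u_*\|\leq e^{C\tau}\|u_0-u_*\|$ while the left side is small. So the lifespan tends to infinity as $\|u_0-u_*\|\to0$.
\end{remark}

\subsection{The corrector}
From now on we fix a regular solution on $[0,\tau_*]$, with mass $M$. Let $\dot F$ be the $\tau$-derivative of $F$ at fixed $(x,v)$, and define
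\begin{equation}\label{eq:r}
r=\frac{Q(F,F)-\dot F}{q_0}=\frac{Q(F,F)-\rd_\tau\sF}{q_0}+\dot V .
\end{equation}
Equation \eqref{eq:OA} says precisely that $\Pi r=0$.

\begin{lemma}\label{lem:chi}
There is $\chi(\tau,x,v)$ with $\cT\chi=r$ such that $\chi$, $\nabla_v\chi$, $\nabla_v^2\chi$ and $\rd_\tau\chi$ are bounded.
\end{lemma}
\begin{proof}
Take $\chi=\frac1{2\pi}\int_0^{2\pi}\vartheta\,(Jr)\circ O_\vartheta\ud\vartheta$. An integration by parts in $\vartheta$ and $\Pi r=0$ give $\cT\chi=r$. Next, $r=(1-\Pi)(Q(F,F)/q_0+\dot V)$. By \eqref{eq:Qmu} and Lemmas~\ref{lem:J} and~\ref{lem:Vdot}, the function $Jr$ is bounded in $W^{2,\infty}(\R^4_Z)$, and it is Lipschitz in $\tau$ with values in $L^\infty$. The same then holds for $\chi$. Finally, $\rd_\tau\zeta_1$ is bounded at fixed $x$.
\end{proof}

\section{The modulated energy}
We first extend $\sF$ to negative energies. Extend $\rd_E\log u$ across $E=0$ by a higher order reflection, cut it off in a short interval to the left of $0$, and integrate. By \eqref{eq:E-derivatives}, applied to $u$ and $\rd_\tau u$, the function $\ell=\log u$ then satisfies, for all $E\in\R$,
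\begin{equation}\label{eq:ell}
\begin{gathered}
|\rd_\tau^i\rd_E^j\rd_w^\alpha\ell|\ls\jap E^{-j/2}\quad(i\leq1,\ j+|\alpha|\leq3),\\
p=1-\rd_E\ell\approx1,\qquad p=1\ \text{ for }E\leq-1.
\end{gathered}
\end{equation}
For $s>0$, define $\se(\tau,s,w)$ by $\sF(\tau,\se,w)=s$. Set
$$h(s)=H-\se(\tau,s,w),\qquad q(s)=s\,p(\tau,\se,w).$$
Then $h(F)=0$, $\rd_sh=1/q$ and $q(F)=q_0$. In particular $h(s)$ has the sign and the size of $\log(s/F)$.

Let $f$ have mass $M$ and be comparable to $F$. Put $g=f-F$, $\psi=\varphi[f]-\varphi[F]$, and
$$\cR=\iint\int_F^fh(s)\ud s\ud v\ud x\approx\Ent(f|F),\qquad\cH=\cR-\frac\sigma2\int\psi'^2\ud x .$$
The constants below do not depend on the bounds for $f/F$ and $F/f$.

\subsection{Coercivity}
\begin{lemma}\label{lem:coercive}
We have $\cH\approx\cR$.
\end{lemma}
\begin{proof}
Let $m_f(y)=\int_{-\infty}^y\rho_f$, where $\rho_f=\int f\ud v$, and define $m_F$ likewise. Let $X(m)$ and $x(m)$, $0<m<M$, be their respective inverses, and put $W^2=\int_0^M(X-x)^2\ud m$. By Fubini's theorem,
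\begin{equation}\label{eq:I}
I:=\frac12\int\psi'^2=\frac12\int(m_f-m_F)^2=\int_0^M\int_{x(m)}^{X(m)}(m_F(y)-m)\ud y\ud m\leq\frac{\rho_F(0)}2W^2 .
\end{equation}

For any $d\in\R$, Young's inequality gives $\int_F^fh\ud s\geq df-\int_0^d\sF(H-h',w)\ud h'$. At the point $y$ we choose $d=V(y)-V(x(m_f(y)))$. Let $\pi(m)=\int_{V(x(m))}^\infty\varrho(U)\ud U$. Integrating in $v$ and $y$, we get
$$\cR\geq\int_0^M\big(V(X)-V(x)\big)\ud m-\int\big(\pi(m_f(y))-\pi(m_F(y))\big)\ud y .$$
Now $\pi(0)=\pi(M)=0$ and $\pi'(m)=-V'(x(m))$. An integration by parts gives $\int\pi(m_f(y))\ud y=\int_0^MXV'(x)\ud m$, and similarly for $m_F$. Since $V'=\Phi'+\sigma(m_F-M/2)$ and $\Phi''\geq1$,
$$\cR\geq\int_0^M\big(V(X)-V(x)-V'(x)(X-x)\big)\ud m\geq\frac12W^2+\sigma I .$$
Thus $\cH\geq W^2/2$, and \eqref{eq:I} yields $I\leq\rho_F(0)\cH$. As $\cR=\cH+\sigma I$, and $\rho_F(0)<1$ when $\sigma=-1$, the lemma follows.
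\end{proof}

\subsection{Norms controlled by the entropy}
Let $\Omega=1+H+|w|^2/2$, so that $F\approx e^{-\Omega}$. Define $\|g\|_*=\|g\|_{L^2_xL^{6/5}_v}+\|g\|_{L^2}$. The Hardy--Littlewood--Sobolev inequality bounds $A[g_1]$ in $L^6_v$, and $b[g_1]$ in $L^2_v$, by $\|g_1\|_{L^{6/5}_v}$. Hence
\begin{equation}\label{eq:HLS}
\iint|A[g_1]||g_2|\ls\|g_1\|_*\|g_2\|_{L^2_xL^{6/5}_v},\qquad\iint|b[g_1]||g_2|\ls\|g_1\|_*\|g_2\|_{L^2}.
\end{equation}

\begin{lemma}\label{lem:norms}
Suppose that $f\leq K_1$, and let $G=\big|\int_F^f\jap{\log s}\ud s\big|\geq|g|$. With constants depending on $K_1$,
$$\|G\|_{L^2_xL^{6/5}_v}^2+\|\jap vg\|_{L^2}^2+\|g\|_{L^1}^2\ls\cR,\qquad\|\Omega g\|_{L^1}\ls\sqrt\cR+\cR .$$
\end{lemma}
\begin{proof}
The bound on $\|g\|_{L^1}$ is Pinsker's inequality. Let $\mathsf r=f\log(f/F)-f+F$ and $n=\max(f,F)$. Then $g^2\leq4n\mathsf r$ and $G\ls|g|\jap{\log n}$. Fix $C_0$ with $F\leq C_0e^{-2-\Omega}$.

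Where $f\leq C_0e^{-\Omega/2}$, we have $G+\Omega|g|\ls\sqrt{\mathsf r}\,e^{-\Omega/8}$, and H\"older's inequality gives all the bounds.

On the remaining set $\Sigma$, we have $\mathsf r\geq\Omega f/2$, $|g|\leq f$ and $G\ls f^{5/6}$. This gives the bounds on $\jap vg$ and $\Omega g$. Finally, since $f$ is bounded,
$$\|G1_\Sigma\|_{L^{6/5}_v}^2\ls\Big(\int f1_\Sigma\ud v\Big)^{5/3}\ls\int|v|^2f1_\Sigma\ud v\ls\int\mathsf r\ud v.\qedhere$$
\end{proof}

\section{The regularized system}
Let $\eta_\kappa$, $0<\kappa\leq1$, be a standard mollifier in $(x,v)$. We will obtain $f$ as a limit of solutions to
\begin{equation}\label{eq:reg}
\rd_tf+v_1\rd_xf-\rd_x(\Phi+\varphi[f])\rd_{v_1}f=\nu Q(\tilde f,f),\qquad\tilde f=\eta_\kappa*f .
\end{equation}
We call a solution on $[0,T]$ \emph{tame} if it belongs to $C([0,T];L^1)$, has mass $M$, is comparable to $F_0$, and satisfies $\nabla_vf\in L^2_{\rm loc}$.

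The chain rule is valid for tame solutions. Indeed, after mollification in $(x,v)$, the commutator with the locally Lipschitz transport field tends to zero \cite{DLode}, and the collision term lies locally in $L^2_{t,x}H^{-1}_v$.

Let $\mu_f=\exp(-|v|^2/2-\Phi-\varphi[f])$ and $k(t)=\|\log(f/\mu_f)(t)\|_\infty$. Since $\varphi[f]=\sigma M|x|/2+O(\iint|y|f)$, we have $\mu_f\approx F_0$, with constants depending only on the first moment of $f$.

\begin{lemma}\label{lem:reg}
If $f_0$ has mass $M$ and is comparable to $F_0$, then \eqref{eq:reg} has a tame solution on any interval $[0,T]$. For $t_1\leq t_2$, it satisfies
\begin{align}
\|f(t_2)\|_\infty&\leq\|f(t_1)\|_\infty\exp\Big(8\pi\nu\int_{t_1}^{t_2}\|f\|_\infty\ud t\Big),\label{eq:sup}\\
k(t_2)&\leq k(t_1)+\int_{t_1}^{t_2}\big(\|\rd_t\varphi\|_\infty+\nu\|c[\tilde f]\|_\infty\big)\ud t.\label{eq:k}
\end{align}
\end{lemma}
\begin{proof}
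Let $f_1$ have mass $M$ and be comparable to $F_0$. Consider the linear equation obtained from \eqref{eq:reg} by using $\varphi[f_1]$ and $\tilde f_1$ as coefficients. We have $|\rd_x\varphi[f_1]|\leq M/2$. The functions $A[\tilde f_1]$, $b[\tilde f_1]$ and $\tilde f_1$ are bounded in terms of $\kappa$ and $M$, and $A[\tilde f_1]$ is locally uniformly positive. Moreover,
$$\iint fQ(\tilde f_1,f)=-\iint A[\tilde f_1]\nabla_vf\cdot\nabla_vf+4\pi\iint\tilde f_1f^2 .$$
Lions' variational theorem, as in \cite[Appendix A]{Degond}, gives a solution in $L^2$ with $\nabla_vf\in L^2_{\rm loc}$.

The comparison principle, and hence uniqueness, holds in this class. To see this, apply the chain rule to the square of the positive part of a difference, and test with a cutoff in $(|v|^2/2+\Phi)/R$. The errors are $O(R^{-1/2})$.

Now $Q(\tilde f_1,\mu_{f_1})=c[\tilde f_1]\mu_{f_1}$. So $e^{\pm\bar k(t)}\mu_{f_1}$ are a supersolution and a subsolution as soon as
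$$\bar k'\geq\|\rd_t\varphi[f_1]\|_\infty+\nu\|c[\tilde f_1]\|_\infty .$$
By \eqref{eq:null}, $\|c[\tilde f_1]\|_\infty\leq C_\kappa\iint\jap v^2f_1$.

We can now choose constants in the following order. The moment estimate gives $\iint(|v|^2+\Phi)f\leq C_1$ on $[0,T]$, independently of $f_1$. The equation then gives $\|\rd_t\varphi[f]\|_\infty+\|\rd_tf\|_{W^{-2,1}}\leq C_2$. If $f_1$ obeys these two bounds and $f_1(0)=f_0$, the barriers give $C_3^{-1}F_0\leq f\leq C_3F_0$.

The functions with initial value $f_0$, mass $M$ and these three bounds form a convex compact subset of $C([0,T];L^2_{\rm weak})$. The map $f_1\mapsto f$ preserves this set. It is continuous, since the coefficients converge strongly and the linear problem has a unique solution. So it has a fixed point. The barriers above give \eqref{eq:k}, and comparison with functions of $t$ alone gives \eqref{eq:sup}.
\end{proof}

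\section{Convergence to the averaged solution}\label{sec:conv}
In this section $\kappa\leq\nu$, $T\leq\tau_*/\nu$, and $f$ is a tame solution of \eqref{eq:reg} on $[0,T]$. All objects built from $\sF$ are evaluated at $\tau=\nu t$. We write $\nabla=\nabla_v$.

\subsection{The entropy estimate}
Assume that $f\leq K_1$. Constants in this subsection depend only on $\ep$, $\sF$, $\tau_*$ and $K_1$. For $\tilde g=\tilde f-F=\eta_\kappa*g+(\eta_\kappa*F-F)$, Lemma~\ref{lem:norms} gives
\begin{equation}\label{eq:gtilde}
\|g\|_*+\|\tilde g\|_*\ls\sqrt\cR+\nu .
\end{equation}
The functions $\psi$ and $\dot V$ are bounded and have decaying derivatives. So
\begin{equation}\label{eq:sym}
\iint\psi\dot F=\sigma\int\psi\dot V''=\sigma\int\psi''\dot V=\iint g\dot V .
\end{equation}

Let $\Xi(s)=\nabla h(s)=(v_1,-\nabla_w\se)$, the gradient being taken at fixed $s$. Let $\gamma=\gamma(h)$ be smooth, with $\gamma=1$ for $h\leq1$ and $\gamma=0$ for $h\geq2$. Evaluating $q$, $\gamma$ and $\Xi$ at $s=f$, we define the dissipation
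$$\cD=\iint q^{-1}A[\tilde f](\nabla f+\gamma q\Xi)\cdot(\nabla f+\gamma q\Xi)\geq0 .$$

\begin{lemma}\label{lem:H}
We have
$$\frac{\mathrm d}{\mathrm dt}\cH+\nu\cD\leq\nu\iint g(r-\dot V)+C\nu(\cR+\nu^2).$$
\end{lemma}
\begin{proof}
Since $f$ is comparable to $F$, the function $h(f)$ is bounded. All the integrations by parts below are then justified by a cutoff in $\Omega$ and Gaussian decay.

\emph{Step 1: The collisionless terms cancel.} The density $\int_F^sh\ud s'$ depends on $(x,v)$ only through $(H,w)$, and its $H$-derivative is $s-F$. The force acting on $f$ is $-V'-\psi'$. Hence
$$\frac{\mathrm d}{\mathrm dt}\cR=\nu\iint\Big(h(f)Q(\tilde f,f)+g\dot V-\int_F^f\rd_\tau\se\ud s\Big)-\iint\psi'v_1g .$$
By the continuity equation, the derivative of $-\frac\sigma2\int\psi'^2$ is $\iint\psi'v_1g-\nu\iint\psi\dot F$. Using \eqref{eq:sym}, we obtain
\begin{equation}\label{eq:dH}
\frac{\mathrm d}{\mathrm dt}\cH=\nu\iint\Big(h(f)Q(\tilde f,f)-\int_F^f\rd_\tau\se\ud s\Big).
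\end{equation}

\emph{Step 2: Removing the derivatives of $f$.} Write $A=A[\tilde f]$ and $b=b[\tilde f]$. We have $\nabla[h(f)]=\Xi+\nabla f/q$. Integrating by parts and completing the square gives
$$\iint h(f)Q(\tilde f,f)=-\cD+\iint\big(X(f)\cdot\nabla f+Y(f)\big),$$
where
$$X(s)=(2\gamma-1)A\Xi+b/p,\qquad Y(s)=\gamma^2q\,\Xi\cdot A\Xi+s\,b\cdot\Xi .$$
Here $p=q/s$. At $s=F$ we have $\gamma=1$ and $\nabla F=-q\Xi$, so $X(F)\cdot\nabla F+Y(F)=0$. Therefore
$$X(f)\cdot\nabla f+Y(f)=\nabla\cdot\int_F^fX\ud s+\int_F^f\Lambda[\tilde f]\ud s,\qquad\Lambda[\tilde f]:=\rd_sY-\nabla\cdot X .$$
Using $s\rd_s\Xi=\nabla(1/p)$ and $\nabla\cdot b=-8\pi\tilde f$, we compute
\begin{equation}\label{eq:Lambda}
\begin{gathered}
\Lambda[\tilde f]=A[\tilde f]:\sN+2(1-\gamma)\,b[\tilde f]\cdot\Xi+\frac{8\pi\tilde f}p,\\
\sN=\rd_s(\gamma^2q\,\Xi\otimes\Xi)-\nabla\big((2\gamma-1)\Xi\big).
\end{gathered}
\end{equation}
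This is linear in $\tilde f$. Put $\Lambda_0=\Lambda[F]-\rd_\tau\se$. Then \eqref{eq:dH} becomes
\begin{equation}\label{eq:dH2}
\frac{\mathrm d}{\mathrm dt}\cH+\nu\cD=\nu\iint\int_F^f\big(\Lambda_0+\Lambda[\tilde g]\big)\ud s .
\end{equation}
Differentiating $\nabla F=-q\Xi$ and using $\nabla q=-q^2\rd_s\Xi$, we find $\sN(F)=\nabla^2F/q_0$. Also $\rd_\tau\se=\rd_\tau\ell/p$, which equals $\rd_\tau\sF/q_0$ at $s=F$. By \eqref{eq:r},
\begin{equation}\label{eq:Lambda0}
\Lambda_0(F)=r-\dot V .
\end{equation}

\emph{Step 3: Pointwise bounds.} We claim that, for all $s>0$,
\begin{equation}\label{eq:claims}
|\Lambda_0(s)-\Lambda_0(F)|\ls|h(s)|,\qquad|\sN|\ls\jap{\log s},\qquad|\Xi|\ls\jap v .
\end{equation}
The last bound follows from $\Xi=(v_1,(w-\nabla_w\ell)/p)$.

For the others, take $(h,v)$ as independent variables, so that $\ell$ and $p$ are evaluated at $(H-h,w)$. Then $\rd_s=q^{-1}\rd_h$, and the gradient at fixed $s$ is $\nabla+\Xi\rd_h$. In these variables,
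$$\Xi=\frac{v-\nabla\ell}p,\qquad\rd_h\log q=p+\rd_h\log p,$$
$$\sN=q^{-1}\rd_h(\gamma^2q\,\Xi\otimes\Xi)-(2\gamma-1)\nabla\Xi-\Xi\otimes\rd_h\big((2\gamma-1)\Xi\big).$$
Let $\lambda=1+\max(h,0)$. Since $v_1^2\leq2H\ls\lambda\jap{H-h}$, \eqref{eq:ell} shows that each $v$-derivative of $\ell$ or $p$ costs at most $\lambda^{1/2}$, and each $h$-derivative costs nothing. Thus
$$\sN=n_2\,v\otimes v+n_1\otimes v+v\otimes n_1'+n_0,$$
where the coefficients $n_2$, $n_1$, $n_1'$, $n_0$ and their $h$-derivatives are $O(\lambda)$.

The quantities $A[F]$, $A[F]v$, $v\cdot A[F]v$ and $\jap vb[F]$ are bounded. So $|\Lambda_0|\ls\lambda$ everywhere, and $|\rd_h\Lambda_0|\ls1$ for $|h|\leq1$. This proves the first bound in \eqref{eq:claims}.

If $h\leq2$, then $|\sN|\ls\jap v^2$ and $s\ls F\ls e^{-|v|^2/2}$, which gives the second bound. If $h>2$, we return to the variables $(s,v)$, in which $\sN=\operatorname{diag}(1,-\nabla_w^2\se)$. When $\se<-1$, we have $p=1$, and $\nabla_w^2\se$ is bounded. When $\se\geq-1$, we have $|\nabla_w^2\se|\ls\jap w^2$ and $s\ls e^{-|w|^2/2}$. This proves \eqref{eq:claims}.

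\emph{Step 4: Conclusion.} By \eqref{eq:Lambda0} and \eqref{eq:claims},
$$\iint\int_F^f\Lambda_0\ud s=\iint g(r-\dot V)+O(\cR).$$
By \eqref{eq:Lambda}, \eqref{eq:claims}, \eqref{eq:HLS} and Lemma~\ref{lem:norms},
$$\iint\Big|\int_F^f\Lambda[\tilde g]\ud s\Big|\ls\iint\Big(|A[\tilde g]|\,G+|b[\tilde g]|\jap v|g|+|\tilde g||g|\Big)\ls\|\tilde g\|_*\sqrt\cR .$$
We insert these into \eqref{eq:dH2} and use \eqref{eq:gtilde}.
\end{proof}

The linear term in Lemma~\ref{lem:H} is too large for Gr\"onwall's inequality. We remove it with the corrector of Lemma~\ref{lem:chi}.

\begin{lemma}\label{lem:corrector-evolution}
We have
$$\Big|\frac{\mathrm d}{\mathrm dt}\iint\chi g-\iint g(r-\dot V)\Big|\ls\cR+\nu^2 .$$
\end{lemma}
\begin{proof}
By \eqref{eq:r}, the difference $g$ satisfies
\begin{equation}\label{eq:g}
\rd_tg+\cT g-\psi'\rd_{v_1}f=\nu\big(Q(\tilde f,f)-Q(F,F)\big)+\nu q_0r .
\end{equation}
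We test with $\chi$. The last term contributes nothing, since $r\chi=\cT(\chi^2/2)$. Thus
$$\frac{\mathrm d}{\mathrm dt}\iint\chi g=\iint gr+\iint\chi\psi'\rd_{v_1}F-\iint g\psi'\rd_{v_1}\chi+\nu\iint\Big(g\rd_\tau\chi+\chi\big(Q(\tilde f,f)-Q(F,F)\big)\Big).$$
As $Q$ conserves mass at each $x$, \eqref{eq:r} and \eqref{eq:sym} give
$$\iint\chi\psi'\rd_{v_1}F=-\iint q_0\chi\cT\psi=\iint q_0r\psi=-\iint\psi\dot F=-\iint g\dot V .$$
The third term is $O(\|g\|_{L^1}^2)=O(\cR)$, because $\|\psi'\|_\infty\leq\|g\|_{L^1}$. In the last term we move both derivatives in $Q$ onto $\chi$. By \eqref{eq:HLS} and \eqref{eq:gtilde}, this term is then $O(\nu(\nu+\sqrt\cR+\cR))$.
\end{proof}

\begin{proposition}\label{prop:stability}
If $f\leq K_1$ on $[0,T]$, then
$$\sup_{[0,T]}\cR+\nu\int_0^T\cD\ud t\ls\cR(0)+\nu^2 .$$
\end{proposition}
\begin{proof}
Since $|\iint\chi g|\ls\sqrt\cR$, Lemma~\ref{lem:coercive} shows that
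$$\mathcal E=\cH-\nu\iint\chi g+C_1\nu^2\approx\cR+\nu^2$$
for a large constant $C_1$. The two previous lemmas give $\mathcal E'+\nu\cD\ls\nu\mathcal E$. We conclude by Gr\"onwall's inequality, as $\nu T\leq\tau_*$.
\end{proof}

\subsection{Pointwise bounds}
We will use the following theorem of Golse--Imbert--Mouhot--Vasseur \cite{GIMV}. Let $G$ be a weak solution of
$$\rd_tG+z\cdot\nabla_yG=\nabla_z\cdot(A\nabla_zG)+B\cdot\nabla_zG+S$$
in $\mathcal Q=(-1,0]\times B_1\times B_1$, with $A$ measurable, bounded and uniformly elliptic, and $B$ bounded. Then $G$ is locally H\"older continuous, and
\begin{equation}\label{eq:GIMV}
|G(0,0,0)|\ls\|G\|_{L^2(\mathcal Q)}+\|S\|_{L^\infty(\mathcal Q)} .
\end{equation}

\begin{proposition}\label{prop:pointwise}
Let $f_0\leq K$ satisfy {\rm(b)} in Theorem~\ref{thm:main}, with $\nu_0$ sufficiently small. Then, on $[0,\tau_*/\nu]$, we have $f\approx F$ and $\|\rd_t\varphi\|_\infty\ls\nu$, uniformly in $\nu$ and $\kappa\leq\nu$.
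\end{proposition}
\begin{proof}
Let $K_1=2\max(K,1+\sup F)$, and let $k_1$ be a constant to be chosen. Suppose that on $[0,T]$
\begin{equation}\label{eq:boot}
\|f\|_\infty\leq K_1,\qquad k\leq k_1 .
\end{equation}
We will improve these bounds to $\frac34K_1$ and $k_1-1$. By \eqref{eq:sup} and \eqref{eq:k}, improved bounds at time $T$ imply \eqref{eq:boot} on a slightly longer interval. So a continuity argument will finish the proof. Constants written $C$ are independent of $k_1$, while those written $C'$ may depend on it.

\emph{Step 1: Consequences of the entropy estimate.} Proposition~\ref{prop:stability} gives $\cR\leq C\nu^2$ and $\int_0^T\cD\ud t\leq C\nu$. Since $\rd_t\varphi=-\frac\sigma2\sign*\int v_1g\ud v$, Lemma~\ref{lem:norms} gives
$$\|\rd_t\varphi\|_\infty+\|\psi\|_\infty+\|\psi'\|_\infty\leq C\nu,\qquad\mu_f\approx e^{-\Omega}.$$
Choose $R=R(k_1)$ so that $f\leq e^{-\Omega/2}$ where $\Omega>R$. On any fixed compact set, $f$ is bounded above and below, $A[\tilde f]$ is uniformly elliptic, and
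$$|\nabla g|\leq|\nabla f+\gamma q\Xi|+C'|g| .$$
Hence, for any fixed compact set $\mathcal K$,
\begin{equation}\label{eq:H1}
\int_0^T\iint_{\mathcal K}\big(|\nabla g|^2+g^2\big)\ud v\ud x\ud t\leq C'\nu .
\end{equation}

\emph{Step 2: An $L^2_tL^\infty$ bound.} Let $m(t)=\sup_{\Omega\leq R}|g(t)|$. We claim that
\begin{equation}\label{eq:m}
\int_0^Tm^2\ud t\leq C' .
\end{equation}
Put $U=\Phi+\varphi[f]$. On compact sets, \eqref{eq:g} takes the form
$$\rd_tg+v_1\rd_xg-U'\rd_{v_1}g=\nu\nabla\cdot(A[\tilde f]\nabla g)-\nu b[\tilde f]\cdot\nabla g+O(C'\nu).$$
Fix $t\geq1$ and a point of $\{\Omega\leq R\}$. Let $(x(s),v(s))$, $-1\leq s\leq0$, be the characteristic of the left side that reaches this point at time $t$, where $s$ is time measured from $t$. It stays in a compact set depending only on $R$. Define
$$G(s,y,z)=g\big(t+s,\,x(s)+\sqrt\nu\,y_1,\,v(s)+\sqrt\nu\,z\big).$$
Then $G$ solves the equation of \cite{GIMV} in $\mathcal Q$, with $|S|\leq C'\nu$ and
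$$B=\nu^{-1/2}\big(U'(x(s)+\sqrt\nu\,y_1)-U'(x(s))\big)e_1-\sqrt\nu\,b[\tilde f].$$
This drift is bounded by $C'$, because $U''=\Phi''+\sigma\rho_f$ is locally bounded.

The rescaling has Jacobian $\nu^2$. By H\"older's and Sobolev's inequalities in $v\in\R^3$,
$$\|g\|^2_{L^2(B_{\sqrt\nu})}\ls\nu\|g\|_{L^6(B_1)}^2\ls\nu\|g\|_{H^1(B_1)}^2 .$$
So \eqref{eq:GIMV} gives, for a compact set $\mathcal K$ depending only on $R$,
$$m(t)^2\leq\frac{C'}\nu\int_{t-1}^t\iint_{\mathcal K}\big(|\nabla g|^2+g^2\big)+C'\nu^2 .$$
We integrate in $t$ and use \eqref{eq:H1}. As $m\leq K_1$ on $[0,1]$, this proves \eqref{eq:m}.

\emph{Step 3: Closing the bootstrap.} By the choice of $R$, we have $f\leq(C+C'm)e^{-\Omega/2}$ everywhere. Then \eqref{eq:null} gives $\|c[\tilde f]\|_\infty\leq C+C'm$. By \eqref{eq:k}, \eqref{eq:m} and the Cauchy--Schwarz inequality,
$$k(t)\leq k(0)+C\tau_*+C'\sqrt\nu\leq C+C'\sqrt\nu .$$
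We take $k_1=C+2$, and then $\nu_0$ small, to get $k\leq k_1-1$.

Finally, $\|f(t)\|_\infty\leq K_1/2$ at $t=0$ and whenever $m(t)\leq1$. By \eqref{eq:m}, every $t\in[0,T]$ is preceded by such a time at distance at most $C'$. Then \eqref{eq:sup} gives $\|f(t)\|_\infty\leq\frac12K_1e^{C'\nu}\leq\frac34K_1$, for $\nu_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion is Proposition~\ref{prop:local}. For the second, let $f_0^\kappa$ be the multiple of $\max(\kappa F_0,\min(f_0,F_0/\kappa))$ that has mass $M$. As $\kappa\to0$, we have $f_0^\kappa\to f_0$ in $L^1$, $\Ent(f_0^\kappa|F_0)\to\Ent(f_0|F_0)$, and $f_0^\kappa\leq K+o(1)$. In case (b), $f_0^\kappa=f_0$ for small $\kappa$.

Let $f^\kappa$ be the solution given by Lemma~\ref{lem:reg} on $[0,\tau_*/\nu]$. In case (a), \eqref{eq:sup} gives $f^\kappa\leq2K/(1-8\pi K\tau_*)$ for small $\kappa$. In case (b), Proposition~\ref{prop:pointwise} gives a uniform bound. In both cases Proposition~\ref{prop:stability} shows that $f^\kappa$ satisfies \eqref{eq:main} with data $f_0^\kappa$.

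We now let $\kappa\to0$ with $\nu$ fixed. The $f^\kappa$ are uniformly bounded, have uniformly bounded energy by Lemma~\ref{lem:norms}, and are equicontinuous in time as distributions. Along a subsequence, $f^\kappa(t)\rightharpoonup f(t)$ in $L^1$ for every $t$, and $\rd_x\varphi[f^\kappa]$ converges locally uniformly.

The coefficients $A[\tilde f^\kappa]$ and $b[\tilde f^\kappa]$ are bounded in $L^2_{\rm loc}$. So $(\rd_t+v_1\rd_x)f^\kappa$ is locally bounded in $L^2_{t,x}H^{-2}_v$. By the averaging lemma of \cite{DLavg}, $\int f^\kappa\theta(v)\ud v$ then converges in $L^2_{\rm loc}$ for each $\theta\in C_c^\infty$. The $L^\infty$ bound controls the singular parts of the kernels $a$ and $\nabla\cdot a$, and the mass controls their tails. It follows that $A[\tilde f^\kappa]\to A[f]$ and $b[\tilde f^\kappa]\to b[f]$ in $L^1_{\rm loc}$.

Thus $f$ is a weak solution of \eqref{eq:VPL}. The estimate \eqref{eq:main} follows from the weak lower semicontinuity of $\Ent$. The additional bounds in case (b) also pass to the limit.
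\end{proof}

\begin{remark}[Optimality of the rate]\label{rmk:sharp}
Let $f_0=F_0$, and suppose that $\sup_{t\leq1}\|f(t)-F(\nu t)\|_{L^1}=o(\nu)$ along a sequence $\nu\to0$. Dividing \eqref{eq:g} by $\nu$ and passing to the limit in distributions gives $r=0$ at $\tau=0$. This means that $Q(F_0,F_0)/q_0+\dot V$ is constant on each orbit.

This fails, for example, if $u_0$ is constant for $E\geq1$ and
$$\theta_0:=\int(|w|^2-2)F_0(0,v)\ud v\neq0 .$$
Indeed, on an orbit of energy $E\geq1$ with $w=0$, the collision term vanishes at the turning point $x_E$. At $x=0$, \eqref{eq:Qmu} gives $Q(F_0,F_0)/q_0\sim\theta_0/\sqrt{2E}$ as $E\to\infty$. So we would have $\dot V(x_E)\sim\theta_0/\sqrt{2E}$. This is impossible, because $\dot V$ approaches its limit at infinity faster than any power.
\end{remark}

\end{document}
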